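\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\step}[2]{\vspace{6pt}\noindent{\bf Step #1.} #2\par\nobreak}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}

\begin{document}

\title[The crossing number is not additive]{The crossing number of knots is not additive under connected sum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 57K10; Secondary 57M15, 57K32}
\keywords{crossing number, composite knot, spatial graph, twist region}

\begin{abstract}
Write $c(K)$ for the crossing number of a knot $K$, and let $T$ be a trefoil. We prove that for every positive integer $n$ there is a knot $K$ with
\[c(K\#T)\leq c(K)-n.\]
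Thus the crossing number is not additive under connected sum, and a composite knot can have a smaller crossing number than one of its summands.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
For a knot $K$ in $S^3$, we write $c(K)$ for the least number of crossings in a diagram of $K$. Joining minimal diagrams of two oriented knots gives $c(K_1\#K_2)\leq c(K_1)+c(K_2)$, and it has long been conjectured that equality always holds \cite[Problem~1.65]{Ki}. This has been proved for alternating knots \cite{Ka,Mu,Th}, for adequate knots \cite{LT}, and for torus knots \cite{Di,Gr}. For arbitrary knots, Lackenby \cite{La1} showed that the crossing number of a connected sum is at least $1/152$ times the sum of the crossing numbers of the summands, and Qiu and Wang \cite{QW} raised the constant to $1/16$. Bounds involving the braid index were found by Ito \cite{It}. The weaker inequality $c(K_1\#K_2)\geq c(K_1)$ is recorded as an open question in \cite{QW}. We show that both statements are false.

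\begin{theorem}\label{thm:main}
Let $T$ be a trefoil. For every positive integer $n$ there is a knot $K$ such that
\[c(K\#T)\leq c(K)-n.\]
\end{theorem}

In particular, the constant in the inequalities of \cite{La1,QW} cannot be raised to $1$. Since $K\#T$ is a satellite of $K$, the inequality between a satellite and its companion asked for in \cite[Problem~1.67]{Ki} fails already for connected sums; see \cite{La2,Ke} for lower bounds that do hold. Our knots are very large, and we do not estimate their size.

Theorem~\ref{thm:main} is incompatible with Theorem~1.4 of the recent preprint \cite{Kw}, which asserts additivity. That assertion rests on Theorem~1.2 of \cite{Kw}. Its proof infers that a trivial tangle can be made crossingless, with its endpoints fixed, when any two of its strings cross an even number of times. A full twist of two strings shows that this inference is not valid in general.

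\vspace{8pt}
\noindent{\bf Outline of the proof.} We first find the phenomenon for spatial graphs and then transfer it to knots. There are three steps.

\step{1}{Construct a weighted graph whose best diagrams can be determined.}
An edge of weight $\omega$ stands for a bundle of parallel strands, so a crossing between two edges costs the product of their weights. Our graph $H$ contains a very heavy plane graph, the {\it floor}. Crossing the floor is expensive, so the other edges follow shortest paths in a metric of our choice. Two trees are attached to the floor. Their vertices could move to cheaper positions, but they are held in place by {\it cables}. To avoid a long detour, a strand has to pass a cable along a zigzag with many self-crossings. A single strand can afford this, while a bundle cannot.

\step{2}{Add an edge which becomes shorter when a trefoil is tied in it.}
We join the two trees by a single strand $k$. In every best diagram of $H$, the shortest route for $k$ forces a certain cycle through $k$ to be knotted. So if this cycle is unknotted, $k$ must take a longer route. On the other hand, we show that $k$ can take the shortest route once a local trefoil has been tied in it. After the weights are replaced by parallel edges, the saving exceeds the cost of all the extra crossings that the knotted strand needs.

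\step{3}{Replace the vertices by tangles.}
Each vertex is replaced by a large grid of long twist regions, so that the graph becomes a knot. The Jones polynomial and hyperbolic Dehn filling show that all these twist regions appear in some minimal diagram of the knot. From that diagram we recover a diagram of the graph, with no loss in the count.

\vspace{6pt}
Heavy frames and weighted edges are familiar from the study of crossing numbers of graphs, for example in \cite{CM}, and they are combined with linking numbers in \cite{MSS}. The ball which contains our trefoil is a relative of Furch's ball with a knotted hole \cite{Fu}. Baker and Motegi \cite{BM} determined the crossing numbers in a coherent twist family up to an additive constant; Step~3 needs an estimate without such an error. Additivity is also known to fail for width \cite{BT} and for unknotting number \cite{BH}, for different reasons.

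\vspace{8pt}
\noindent{\bf Organization.} Section~\ref{sec:H} defines $H$. Section~\ref{sec:k} defines the additional edge and finds the local trefoil. Section~\ref{sec:cost} studies the diagrams of $H$ of least cost, and Section~\ref{sec:graph} deduces the version of Theorem~\ref{thm:main} for spatial graphs. Section~\ref{sec:knot}, which passes from graphs to knots, completes the proof.

\section{The weighted graph}\label{sec:H}
In this section we construct $H$. Spatial graphs are piecewise linear and are taken up to ambient isotopy, so their vertices are not rigid. The least number of crossings in a diagram of $G$ is written $c(G)$. We identify the complement of two points of $S^3$ with $S_0\times\mathbb{R}$, where $S_0=\mathbb{R}^2\cup\{\infty\}$. The second coordinate is the {\it height}, and diagrams lie in $S_0$.

A crossing is {\it mixed} if its strands belong to different edges. A {\it loop} of an arc in a diagram is the part between the two passages through a self-crossing. By deleting loops one after another we can make any arc simple. We use two elementary remarks.
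\begin{itemize}
\item[(P)] Let $\alpha$ and $\beta$ be arcs of a diagram which lie in a disk, with the ends of $\beta$ on its boundary. If they cross exactly once, then the crossing lies on no loop of $\alpha$. Indeed, a closed curve in the disk meets $\beta$ an even number of times.
\item[(W)] A labelling of the arcs of a diagram by elements of a group defines a homomorphism from the group of the graph if all the Wirtinger relations hold except possibly the one at a single vertex. Indeed, any one relation follows from the others.
\end{itemize}

\subsection{The metric}
Let $\Gamma\subset S_0$ be the plane graph in Figure~\ref{fig:Gamma}. It is invariant under the half-turn about the origin, and a prime always denotes the image of an object under this half-turn. The {\it axis} is the path
\[P,V_6',\ldots,V_1',V_1,\ldots,V_6,P'.\]
The {\it upper row} is the path $M_1^-,M_1^+,M_2^-,\ldots,M_6^+,O$, where $O=\infty$, and its image is the {\it lower row}. Put $Z(i)=Z_1$ for $i\leq3$ and $Z(i)=Z_2$ for $i\geq4$. Up to the half-turn, the edges and their lengths are as follows.
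\[
\begin{array}{c|c|c|c|c|c|c}
V_1'V_1&\text{other axis edges}&\text{row edges}&V_iM_i^{\pm}&PO&PZ_j&M_i^{\pm}Z(i)\\ \hline
150&3&1&100&100&240&300
\end{array}
\]
Let $d$ be the distance in $\Gamma$, and let $X=(M_1^-)'$.

\begin{figure}[h]
\begin{tikzpicture}[scale=0.7,every node/.style={font=\scriptsize}]
\foreach \r in {0,180}{
\begin{scope}[rotate=\r]
\draw[very thick] (0,0)--(7,0);
\draw[->] (7,0)--(8,0);
\draw[->] (0.75,1)--(8,1);
\foreach \i/\z in {1/2,2/2,3/2,4/5,5/5,6/5}{
\draw (\i,0)--(\i-0.25,1)--(\z,2.2)--(\i+0.25,1)--cycle;
\fill (\i,0) circle (2pt) (\i-0.25,1) circle (2pt) (\i+0.25,1) circle (2pt);}
\draw (-7,0) .. controls (-5,1.8) and (-1,2.2) .. (2,2.2);
\draw (-7,0) .. controls (-6,3.2) and (2,3.6) .. (5,2.2);
\fill (7,0) circle (2.5pt) (2,2.2) circle (2pt) (5,2.2) circle (2pt);
\end{scope}}
\node[below] at (-7,0) {$P$}; \node[above] at (7,0) {$P'$};
\node[below] at (1,0) {$V_1$}; \node[below] at (5.8,0) {$V_6$};
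\node[above] at (-1,0) {$V_1'$};
\node[left] at (0.75,1) {$M_1^-$}; \node[above right] at (6.15,1) {$M_6^+$};
\node[right] at (-0.75,-1) {$X$};
\node[right] at (2,2.3) {$Z_1$}; \node[right] at (5,2.3) {$Z_2$};
\node at (-2.8,1) {$F$}; \node at (2.8,-1) {$F'$};
\node[right] at (8,0.5) {$O$}; \node[left] at (-8,-0.5) {$O$};
\end{tikzpicture}
\caption{The graph $\Gamma$. The axis is thick, and the arrows end at $O$.}\label{fig:Gamma}
\end{figure}

\begin{lemma}\label{lem:metric}
(1) The axis is the only shortest path from $P$ to $P'$. Its length is $186$.

(2) The edge $PZ_j$ is the only shortest path between its ends.

(3) $d(V_i,Z(i))=400$, and the only shortest paths are $V_iM_i^{\pm}Z(i)$.

(4) $d(P,X)=112$, and the only shortest path consists of $PO$ and the lower row. Also $d(X,X')=24$.

(5) For every vertex $R$ we have $d(R,Z_1)+d(R,Z_2)+d(R,X)\geq592$, with equality only for $R=P$.
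\end{lemma}

\begin{proof}
Every edge leaving the axis has length at least $100$, which gives (1). A path to $Z_j$ ends with $PZ_j$ or with an edge of length $300$. This gives (2), and also (3) because $d(V_i,P)\geq168$. For (4), a path from $P$ to $X$ which leaves the axis at $V_i'$ has length at least $3(7-i)+100+2(i-1)\geq113$, and the other alternatives are longer.

The sum in (5) is at least $720$ if $R$ is $Z_1$ or $Z_2$. Otherwise $d(R,Z_j)\geq\min\{300,240+d(R,P)\}$. If both distances are at least $300$, the sum is at least $600$. If not, then by (4) it is at least $592+\min\{60,d(R,P)\}$.
\end{proof}

\subsection{The floor}
Cut a regular neighborhood of $\Gamma$ in $S_0$ along one arc across each edge. We call these arcs {\it doors} and the resulting disks {\it rooms}, and we name them after the edges and vertices of $\Gamma$. The disks outside the neighborhood are {\it hills}, and the ends of the doors divide their boundaries into {\it walls}. Subdivide every wall by at least one new vertex. These new vertices are {\it anchors}, and we take as many as are needed below. Finally, place a vertex inside each hill and join it by {\it spokes} to all the vertices on the boundary of that hill.

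The {\it floor} $\Phi$ is the resulting graph, placed at height $0$. Its faces are the rooms and some triangles which contain no door. Each face is bounded by a cycle, and two faces meet in at most a vertex or an edge. So $\Phi$ is 3-connected. By theorems of Whitney and Tutte, its embedding in $S_0$ is unique up to homeomorphism, and it stays connected when the boundary cycle of a face is deleted; see \cite[Chapter~4]{Ds}.

Let $F$ be the hill surrounded by $P,V_6',\ldots,V_1',V_1,M_1^-,Z_1$. The door $\delta=V_1'V_1$ joins $F$ to $F'$.

\subsection{The cables}
Let $m$ be a large integer. Fix $i$, put $Z=Z(i)$, and let $\Omega_i$ be the disk formed by the rooms $V_i,M_i^-,M_i^+,Z$ and the two hills between them. The $i$-th {\it cable} lies over $\Omega_i$. It consists of $2m$ edges $\lambda_1,\ldots,\lambda_m,\rho_1,\ldots,\rho_m$, called {\it lines}, and two more edges $\sigma,\tau$. All their ends are distinct anchors.

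The lower wall of $V_i$ lies on $F'$. From left to right it carries the {\it near ends} of $\lambda_m,\ldots,\lambda_1$, an anchor $f_i$, an end of $\sigma$, and the near ends of $\rho_m,\ldots,\rho_1$. The edge $\sigma$ runs in $V_i$ to the wall between the doors $V_iM_i^{\pm}$. The $\lambda_s$ pass through $M_i^-$ and end on the wall of $Z$ just to the right of the door $M_i^+Z$. The $\rho_s$ pass through $M_i^+$ and end on the wall of $Z$ just to the left of the door $M_i^-Z$. These {\it far ends} are ordered so that the ends of any two lines alternate on $\partial\Omega_i$. The edge $\tau$ runs in $Z$ and joins these two walls just beyond the far ends.

Any two lines cross exactly once, and no line crosses $\sigma$ or $\tau$. The $\lambda_s$ cross the $\rho_t$ in $Z$. The other crossings lie in $V_i$, and we arrange that the region between the two families has a side on every line. For instance, each family can be drawn as a set of tangents to a convex arc. The edges $\sigma,\tau$ have height $0$. Apart from vertical segments at their ends, the lines are horizontal, and their heights lie in $(2,3)$ and decrease in the order
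\begin{equation}\label{eq:order}
\lambda_1,\rho_1,\lambda_2,\rho_2,\ldots,\lambda_m,\rho_m.
\end{equation}
The half-turn gives six more cables. Different cables have disjoint projections.

\subsection{The trees and the weights}
The tree $A$ has vertices $p,a_1,a_2$ at height $6$ over $P,Z_1,Z_2$, and the following edges.
\begin{itemize}
\item Two {\it legs} $pa_j$, which run at height $6$ through the doors $PZ_j$.
\item Six {\it tails} $e_i$. The tail $e_i$ leaves $f_i$ and runs at height $1$ between the $\lambda_s$ and $\sigma$, through $M_i^-$, and into $Z(i)$, where it passes once under each line of its cable. Then it rises vertically to height $6$, crosses $\tau$, and ends at the vertex $a_j$ in $Z(i)$.
\item An edge $x$, which leaves $p$, runs at height about $7$ through $O$ and the lower row, and descends to an anchor of $X$ on $F'$. It crosses once each line and tail which passes through that row.
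\end{itemize}
The tree $A'$ is the image of $A$. In $O$, the edges $x$ and $x'$ form a {\it clasp}: they cross twice, and each passes first under and then over the other.

The graph $H$ is the union of $\Phi$, the twelve cables and the two trees, with {\it every tree edge replaced by five parallel copies}. We call this embedding and its diagram the {\it model}. All crossings of the model are mixed. When we form a cycle, a tree edge means any one of its copies.

Put $w=10^5$, $W=w^3$ and $L=wmW$, and assign weights as follows.
\[
\begin{array}{c|c|c|c|c}
\text{legs},\,x,\,x'&\text{tails}&\text{cable edges}&\text{door of length }\ell&\text{walls, spokes}\\ \hline
1&w&W&\ell L&L^2
\end{array}
\]

\begin{definition}
The {\it cost} of a mixed crossing is the product of the weights of its two edges. The {\it cost} $E(D)$ of a diagram $D$ of $H$ is the total cost of its mixed crossings.
\end{definition}

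The model has cost $E_0=E_1+E_2+E_3$, where
\begin{align*}
E_1&=12\bigl(800mWL+m(2m-1)W^2\bigr),\\
E_2&=60w\bigl(400L+(2m+1)W\bigr),\\
E_3&=10\bigl(592L+12mW+30w\bigr)+50.
\end{align*}
Here $E_1$ counts the crossings which involve no tree edge, $E_2$ those of tails with doors and cables, and $E_3$ the rest. The term $50$ comes from the clasp. We have
\begin{equation}\label{eq:budget}
E_0<L^2,\qquad E_2+E_3<24001\,wL,\qquad E_3<5921\,L.
\end{equation}

\section{The additional edge and the local trefoil}\label{sec:k}
In this section we join $p$ to $p'$ by an edge which follows the axis, and we show that this edge contains a local trefoil. The five copies of a tree edge are treated as one thin edge.

For each cable, choose an arc $\zeta_i$ over $V_i$, the {\it zigzag}, as follows. It starts at height $6$ directly above $e_i$, is vertical down to height $3$, and descends monotonically to a point of $e_i$. Its projection stays in the region between the two families of lines, except for one small hook around each line, in the order \eqref{eq:order}. At a hook it crosses over the line and returns under it.

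Thus, at the height of each line, $\zeta_i$ lies to the left of that line if it is a $\lambda_s$, and to the right if it is a $\rho_s$. The same is true of the vertical segment of $e_i$ in $Z(i)$. Choose coordinates $(u,v)$ on the part of $\Omega_i$ below $\tau$, so that the lines are graphs over the $v$-axis and $e_i$ lies over $u=0$. Interpolating between the two arcs gives a disk $\Delta_i$ of the form $u=g(v,z)$, with height $z\in[1,6]$, which keeps to these sides of the lines and is vertical above height $3$. Its boundary consists of $\zeta_i$, an arc of $e_i$, and an arc at height $6$. It misses the rest of $H$. The half-turn gives disks $\Delta_i'$.

Let $k_*$ be the edge which runs from $p$ to $p'$ at height $5$ through the rooms of the axis, with the following modification. In each $V_i$ it is directed to meet $\Delta_i$ at a point close to $\zeta_i$. Instead of piercing the disk, it follows $\zeta_i$ down on one side, passes under $e_i$, and follows $\zeta_i$ up on the other side. It does the same in each $V_i'$.

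Let $\kappa_*$ be the cycle formed by $k_*,x,x',\delta$ and two spokes in each of $F,F'$. Let $\gamma$ be the cycle formed by $x$, the leg $pa_2$, the tail $e_6$ and two spokes of $F'$.

\begin{proposition}\label{pro:ball}
The cycles $\gamma$ and $\gamma'$ have linking number $0$, and $\kappa_*$ is a trefoil. There is a 3-ball $B$ above height $1/2$ which misses $H$ and meets $k_*$ in one arc, and this arc is knotted as a trefoil.
\end{proposition}

\begin{proof}
We apply two isotopies supported above height $1/2$. First, lift each tail across its disk $\Delta_i$, so that it climbs the zigzag and continues at height $6$. Then $k_*$ can be straightened to height $5$, where it passes once under each tail. Each tail now meets the sphere $\Pi$ of height $4$ just beyond this crossing. Only $A$, $A'$ and $k_*$ have points above $\Pi$.

Secondly, let $x_0$ be the overpass with the same ends as $x$ which runs from $P$ through $O$ into the hill surrounded by $O,P',V_6,M_6^+$, crosses over $k_*$ between $V_6$ and $P'$, and continues through $F'$. We can choose it so that $x_0$ and $x_0'$ have disjoint projections. An overpass can be isotoped to any other overpass with the same ends. Starting from $x_0\cup x_0'$, replace $x_0$ by an overpass along the route of $x$. It crosses $x_0'$ once, in $O$. The part of $x_0'$ after this crossing is still an overpass. Replace it by an overpass which crosses back over $x$ and follows the upper row. The result is $x\cup x'$ with its clasp. So we may use $x_0,x_0'$ in place of $x,x'$.

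Now $A$ and $A'$ project to disjoint embedded trees, and $\gamma,\gamma'$ have disjoint projections. This gives the first assertion. Going from $p$, the cycle $\kappa_*$ passes under $x_0'$, over $\delta$ and under $x_0$, and then meets these three crossings again in the same order. So it is a trefoil.

Join the seven points of $A\cap\Pi$, in order, by an arc in $\Pi$ which runs beside $k_*$ from $e_1$ to $e_6$ and then beside $x_0$. Together with the tree, this arc bounds six disks, one between each two consecutive branches. Wherever their projections meet that of $k_*$, we place them above $k_*$. Their union is a disk $Q$ which contains the part of $A$ above $\Pi$, meets $\Pi$ in an arc, and meets $k_*$ only in $p$. The disks $Q$ and $Q'$ have disjoint projections.

Hence a regular neighborhood of the union of $Q$, $Q'$ and the ball below $\Pi$ is a 3-ball. It contains $H$. Let $B$ be the complementary ball. The part of $\kappa_*$ outside $B$ runs along $\partial Q$, along a simple path in the floor, and along $\partial Q'$, so it is an unknotted arc. Therefore $k_*\cap B$ has the knot type of $\kappa_*$.
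\end{proof}

\begin{definition}
Let $k$ be obtained from $k_*$ by replacing $k_*\cap B$ with an unknotted arc in $B$. Let $\kappa$ be the corresponding cycle of $H\cup k$. It is a trivial knot.
\end{definition}

\section{Diagrams of least cost}\label{sec:cost}
In a diagram of a graph containing $H$, the {\it floor cost} of an edge outside $H$ is the sum of the weights of the floor edges at its crossings with $\Phi$. This section proves the following.

\begin{theorem}\label{thm:cost}
If $m$ is large enough, then every diagram of $H$ has cost at least $E_0$. If a diagram of $H\cup k$ restricts to a diagram of $H$ of cost $E_0$, then:

(1) after loops are deleted, the floor is embedded as in the model, and $p,p'$ lie in the rooms $P,P'$;

(2) the floor cost of $k$ is at least $187L$.
\end{theorem}

Let $D$ be a diagram of $H$ with $E(D)\leq E_0$. The proof has six steps.

\step{1}{The floor is standard.}
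Since $E_0<L^2$, different floor edges do not cross, and walls and spokes have no mixed crossings. Deleting loops from the floor edges gives an embedding of $\Phi$ in $S_0$. After turning $D$ over if necessary, we identify it with the embedding in the model. No cable edge or tree has all its anchors on one triangle, so they all lie in the union of the rooms. Each of their edges therefore determines a walk in $\Gamma$. If the edge has weight $\omega$ and the walk has length $\ell$, its crossings with doors cost at least $\omega\ell L$.

\step{2}{The cables are almost standard.}
A line whose walk is shortest lies in its disk $\Omega_i$, by Lemma~\ref{lem:metric}(3), and any two such lines of one cable cross. A cable edge whose walk is not shortest costs at least $WL$ more at the doors, and it saves less than $2mW^2<WL/2$ on these forced crossings. Since $WL/2>E_2+E_3$, all cable edges have shortest walks. In particular $\sigma$ stays in $V_i$ and $\tau$ stays in $Z(i)$.

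The forced crossings cost $E_1$. By \eqref{eq:budget}, all the other crossings together cost less than $24001wL$. Hence fewer than $24001wL/W^2<m/4$ of them lie between cable edges. Call an index $s$ of a given cable {\it good} if $\lambda_s$ and $\rho_s$ miss $\sigma\cup\tau$ and cross each other line of the cable exactly once. Every cable has at least $m/2$ good indices. For these, $\lambda_s$ passes through $M_i^-$ and $\rho_s$ through $M_i^+$, and the two families are disjoint outside $Z(i)$.

We also see that the tails have at most $24000$ crossings with doors, and $O(m)$ mixed crossings in all. Here and in the next step, the implied constants do not depend on $m$.

\step{3}{Of the three tails at $a_j$, at most one has two copies which avoid $Z_j$.}
Suppose that $e_i$ and $e_l$ each have two such copies. With two spokes of $F'$, they form cycles $\gamma_1,\gamma_2$ which have no copy of a tail in common. Let $I$ be the set of good indices of the $i$-th cable. Let $\Theta$ consist of the lines with indices in $I$, the arc of the wall spanned by the near ends of the $\lambda_s$, the corresponding arc for the $\rho_s$, and the path which joins all the far ends through two walls and $\tau$. It is disjoint from $\gamma_1$ and $\gamma_2$. Put $\pi=\pi_1(S^3\setminus\Theta)$.

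In the model the lines form a braid. So $\pi=\cL_0*\cR_0$, where the factors are generated by the meridians at the near ends of the $\lambda_s$ and of the $\rho_s$. Each factor is carried by the boundary of a neighborhood of the corresponding arc of the wall. Over $V_i$, the Wirtinger meridians of the two families lie in $\cL_0$ and $\cR_0$ respectively. Move $e_i$ across $\Delta_i$ to the zigzag. We find that each $\gamma_r$ is conjugate to a product of such meridians or their inverses, one for each line of $\Theta$, in the order \eqref{eq:order}.

Let $\cL$ be the abelian group with generators $\lambda_s$, $s\in I$, and the single relation that their product is trivial. Define $\cR$ similarly. We use $D$ to define an epimorphism $\varphi:\pi\to\cL*\cR$. Outside $Z_j$, label all arcs of each line by its own generator. The relations there hold, since the two families do not cross. In $Z_j$, by (P), no loop of a line contains a mixed crossing of $\Theta$. After loops are deleted, the lines in $Z_j$ are simple arcs with consecutive initial points, and any two cross at most once. So they form the projection of a braid, along which the labels extend. We keep the labels constant along loops and apply (W).

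The map $\varphi$ sends $\cL_0$ and $\cR_0$ into conjugates of $\cL$ and $\cR$. Two such conjugates generate $\cL*\cR$ only if they fix adjacent vertices of its Bass--Serre tree. So after a conjugation we have $\varphi(\cL_0)\subset\cL$ and $\varphi(\cR_0)\subset\cR$. Thus $\varphi(\gamma_r)$ is conjugate to the cyclically reduced word
\[\prod_{s\in I}\lambda_s^{\pm1}\rho_s^{\pm1}.\]
Since $\gamma_r$ avoids $Z_j$, its undercrossings in $D$ spell this conjugacy class in the letters $\lambda_s^{\pm1},\rho_s^{\pm1}$. Read periodically, they trace a path in the Bass--Serre tree which passes every edge of the invariant line of this element. Cutting at the first visits to these edges, we divide $\gamma_r$ into consecutive arcs, each of which spells one syllable of the word.

An arc which spells $\lambda_s^{\pm1}$ crosses either $\lambda_s$ or all the other $\lambda_t$ with $t\in I$, and similarly for $\rho_s$. By Step~2, the second possibility occurs for only $O(1)$ arcs. Also, only $O(1)$ arcs cross a door or meet a spoke or $a_j$. So, for all but $O(1)$ indices $s\in I$, each $\gamma_r$ contains an arc $c_{r,s}$ in the room $V_i$ which joins $\lambda_s$ to $\rho_s$. For fixed $r$ these are disjoint subarcs of $\gamma_r$.

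Let $s<t$ be two such indices, and suppose that $c_{1,s}$ misses $\lambda_t\cup\rho_t$. We consider the sides of the lines in $V_i$ by intersection numbers modulo $2$. The arc $c_{1,s}$ lies to the right of $\lambda_t$ and to the left of $\rho_t$. The line $\lambda_s$ starts to the right of $\lambda_t$ and crosses it only once, so its part before $c_{1,s}$ misses $\lambda_t$. The line $\rho_s$ starts to the right of $\rho_t$, so its part after $c_{1,s}$ misses $\rho_t$. These two parts and $c_{1,s}$ form a path from the near end of $\lambda_s$ to the door $V_iM_i^+$, and this path separates $\lambda_t$ from $\rho_t$. Hence $c_{2,t}$ crosses it.

Thus, for every such pair, either $c_{1,s}$ crosses $\lambda_t\cup\rho_t$, or $c_{2,t}$ crosses $c_{1,s}\cup\lambda_s\cup\rho_s$. Different pairs give different mixed crossings. So the tails have at least $m^2/8-O(m)$ mixed crossings, which contradicts Step~2 when $m$ is large. We now fix such an $m$. The same conclusion holds for $A'$.

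\step{4}{The trees follow the walks of the model.}
Suppose that $a_j$ lies in a room at distance $h>0$ from $Z_j$. By Step~3, at least eight of the fifteen copies of its tails enter $Z_j$. Their walks have length at least $400+h$, and the others have length at least $400-h$. So the total exceeds $15\cdot400$. By Step~2, the sixty copies of tails have total length at most $60\cdot400$. Hence $a_j\in Z_j$ and $a_j'\in Z_j'$, and every tail has a shortest walk.

Let $\beta$ be a line or the edge $\tau$ of the $i$-th cable. Its ends separate $f_i$, on $\partial\Omega_i$, from the doors by which the other two tails leave $Z(i)$. So $\beta$ crosses either all five copies of $e_i$ or all ten copies of the other two tails. The crossings of tails with doors and cables therefore cost at least $E_2$.

At most $E_3<5921L$ remains. By Lemma~\ref{lem:metric}(2),(4),(5), we have $p\in P$ and $p'\in P'$, and the edges of weight $1$ have the same walks as in the model. Then each copy of $x$ or $x'$ crosses every line and every tail which passes through its row.

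The crossings found so far cost $E_0-50$, and $w>50$. So any further mixed crossing lies between two edges of weight $1$, and all other pairs of edges cross exactly as often as in the model. In particular, nothing crosses $\sigma$, the tail $e_i$ passes through $M_i^-$, and it crosses each $\rho_s$ once, in $Z(i)$. The planar direction of each of these crossings of $e_i$ with $\rho_s$ is as in the model, since it is an intersection number in a disk. The same holds for the crossings with doors, and for those of $x,x'$ with tails.

\step{5}{The clasp is present.}
We first note the following fact.
\begin{itemize}
\item[(S)] Let $\alpha$ be a path in $A\cup A'\cup k$ between two anchors, and let $R$ be a room which contains neither anchor. If $\alpha$ crosses $\partial R$ exactly twice in a diagram, then it passes over at both crossings or under at both.
\end{itemize}
Indeed, we can close up $\alpha$ by a path in $\Phi$ which misses $\partial R$. In the model, the resulting cycle misses the disk $R$, so its linking number with $\partial R$ is $0$.

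Let $\rho$ be the line $\rho_1$ of the sixth cable, and let $\eta$ be the cycle formed by $e_5$, $e_6$ and two spokes. Close up $\rho$ by the path in the floor which runs from its far end along $\partial Z_2$ through the doors $M_6^{\pm}Z_2$, then down the right side of $\partial\Omega_6$, and along the lower wall of $V_6$. This cycle is disjoint from $\eta$ and crosses it exactly twice, in the model and in $D$. In the model $e_6$ passes over the door $M_6^-Z_2$ and under $\rho$, so the linking number is $\pm1$. Hence both crossings are the same in $D$. By symmetry, $e_6'$ passes over the corresponding door. Applying (S) along $e_6'$, the leg $p'a_2'$ and $x'$, we see that $x'$ passes over every door that it crosses. So does $x$.

Next, close up $\rho$ in another way, by the left side of $\partial\Omega_6$ and two spokes of $F'$. Let $\Theta_1$ be the union of this cycle and $\eta$. The two cycles meet at the central vertex of $F'$. The only mixed crossing of $\Theta_1$ in $D$ is the one where $\rho$ passes over $e_6$, in $Z_2$. By (P) and (W), there is a homomorphism from the group of $\Theta_1$ to the free group on $g,h$, under which the cycle through $\rho$ has label $g$, the part of $e_6$ outside $Z_2$ has label $h$, and $e_5$ has label $ghg^{-1}$, for suitable orientations.

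The cycle $\gamma'$ lies above $\Theta_1$ in the model, so it is null-homotopic in the complement of $\Theta_1$. In $D$ it crosses $\Theta_1$ at $\rho$, $e_6$, the door $M_5^+M_6^-$ and $e_5$, and it passes over the door. By abelianizing, we see that it passes over $\rho$, and either over both tails or under both. In the second case its image is a commutator of $g$ and $h$, up to conjugacy and inverses, and this is nontrivial. So $x'$ passes over $e_6$. By symmetry, $x$ passes over $e_6'$.

The crossings between $\gamma$ and $\gamma'$ are these two and those between $x$ and $x'$. The first two have the same signs as in the model. Comparing linking numbers, we find that $x$ and $x'$ cross at least twice, and that if they cross exactly twice then both signs are as in the clasp. This applies to all $25$ pairs of copies. Hence $E(D)=E_0$, every pair crosses exactly twice, and there are no other mixed crossings. This proves the first assertion of Theorem~\ref{thm:cost} and part (1).

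\step{6}{The edge $k$ cannot follow the axis.}
Suppose that $D$ extends to a diagram of $H\cup k$ in which $k$ has floor cost less than $187L$. By Lemma~\ref{lem:metric}(1), $k$ crosses each door of the axis once and has no other crossing with the floor. Apply (S) to $x\cup k\cup x'$ in the rooms $P,V_6',\ldots,V_1'$. Since $x$ passes over the door $PO$, the edge $k$ passes over $\delta$.

The copies of $x$ have disjoint projections in $O$. Choose the copy nearest to the doors used by $x'$. If a loop is deleted from it, it still separates these doors from the other copies, which $x'$ crosses. So both of its crossings with $x'$ survive, and neither lies on a loop. Choose a copy of $x'$ in the same way, and form $\kappa$ with these copies.

The two crossings of $x$ with $x'$ and the crossing of $k$ with $\delta$ cut $\kappa$ into six arcs. Every other crossing of $\kappa$ is a self-crossing of one of these arcs. This follows from the previous paragraph in $O$, from (P) for $\delta$, and elsewhere from the fact that $x\cup k\cup x'$ visits no other room twice. Each of the six arcs therefore contributes only a connected summand. Deleting their loops leaves a diagram with three crossings, and these are the same as for $\kappa_*$ in the model. So $\kappa$ has a trefoil summand. But $\kappa$ is trivial. This finishes the proof of Theorem~\ref{thm:cost}. \qed

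\section{Estimation of crossing numbers of spatial graphs}\label{sec:graph}
In this section we replace the weights by parallel edges. The following conditions will allow us to pass to knots.

\begin{definition}\label{def:adm}
Let $G$ be an oriented spatial graph. Suppose that each vertex $v$ is given a small ball $B_v$ with an equatorial disk containing $G\cap B_v$. We call $G$ {\it admissible} if:

(1) no edge joins a vertex to itself, and $G$ is connected and stays connected when a vertex and an edge are deleted;

(2) every edge lies in an unknotted cycle;

(3) each vertex has valence at least $6$, and the edges point alternately inward and outward around its equatorial disk.
\end{definition}

\begin{theorem}\label{thm:graph}
For every $n$ there is an admissible graph $G$ with the following property. The graph $G_*$ obtained by tying a local trefoil in a certain edge has a diagram $D_*$ with at most $c(G)-n$ crossings, in which the equatorial disks lie flat and are not crossed.
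\end{theorem}

\begin{proof}
Let $N$ be a large even integer. In $H\cup k$, replace each edge of $H$ of weight $\omega$ by a bundle of $\omega N$ edges which are parallel in the model diagram. Add one more parallel copy $\bar x$ of $x$ and one more copy $\bar x'$ of $x'$. Finally, join the anchors of $x$ and $x'$ by an edge $y$ which runs along the two rows at height $1/2$. This is $G$. Using $k_*$ in place of $k$ gives $G_*$, which differs from $G$ by a local trefoil by Proposition~\ref{pro:ball}.

Let $D_*$ be the diagram of $G_*$ given by the model. Group the edges of each bundle into adjacent pairs, and orient each pair counterclockwise around the strip between its members. Orient the cycle formed by the four single edges $k_*,\bar x',y,\bar x$. Near each of its four vertices, swing the end of $k_*$ or $y$ across edges of weight $1$, until it is adjacent to $\bar x$ or $\bar x'$ on the side which makes the orientations alternate. Then choose the balls $B_v$ small and disjoint from $B$, with horizontal equatorial disks. This gives (3) of Definition~\ref{def:adm}. Condition (1) holds because $H$ has no cut vertex and its edges have been multiplied. For (2), we use $\kappa$ for $k$, a path in the floor for $y$, and a parallel edge in all other cases.

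The four single edges cross doors of total weight $(186+112+112+24)L=434L$. The other edges of $H$ which they cross have total weight less than $1000mW=L/100$, counted with multiplicity. The crossings among the single edges do not depend on $N$. So, as $N\to\infty$, the number of crossings in $D_*$ is at most
\[E_0N^2+\Bigl(434+\frac1{100}\Bigr)LN+O(1).\]

Now take any diagram of $G$. Choose one edge from each bundle, uniformly and independently. The chosen edges give a diagram of $H$, which extends to a diagram of $H\cup k$. Let $E$ be its cost, and let $Y$ be the total floor cost of the four single edges. A crossing between bundles of sizes $\omega N$ and $\omega'N$ survives with probability $1/(\omega\omega'N^2)$, and a crossing of the first bundle with a single edge survives with probability $1/(\omega N)$. So the number of crossings is at least the expectation of $EN^2+YN$.

By Theorem~\ref{thm:cost} and Lemma~\ref{lem:metric}(4), either $E\geq E_0+1$, or $E=E_0$ and $Y\geq(187+112+112+24)L$. Hence $c(G)\geq E_0N^2+435LN$ for $N\geq435L$. The difference between the two bounds tends to infinity.
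\end{proof}

\section{From spatial graphs to knots}\label{sec:knot}
In this section we prove the following theorem, which does not depend on the construction of $H$, and we deduce Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:knot}
Let $G$ be admissible. There are tangles in the balls $B_v$, given by diagrams in the equatorial disks with $\nu$ crossings in total, such that replacing each $G\cap B_v$ by its tangle gives a knot $K$ with
\[c(K)\geq\nu+c(G).\]
\end{theorem}

We use the JSJ decomposition, Mostow--Prasad rigidity, and Thurston's Dehn filling theorem \cite{Tn}. The last says that if some cusps of a finite-volume hyperbolic 3-manifold are filled along slopes tending to infinity, then the results are eventually hyperbolic, the cores are geodesics whose lengths tend to $0$, and the lengths of the other primitive closed geodesics stay bounded below. We also use the fact that the fully augmented link of a connected, prime, twist-reduced diagram with at least two twist regions is hyperbolic \cite{Ad,Pu}.

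\begin{lemma}\label{lem:cone}
Let $\Theta$ be a graph lying on a sphere in $S^3$, with two vertices joined by at least three edges. If a sphere $S$ meets each edge transversely in one point, then in each ball bounded by $S$ the graph is a cone on $\Theta\cap S$.
\end{lemma}

\begin{proof}
The exterior of $\Theta$ is the product of a planar surface and an interval. Any sphere meets all the edges with the same parity, so the punctured sphere $S$ is incompressible. By \cite[Section~3]{Wa} it is isotopic to a level surface.
\end{proof}

\step{1}{We construct a family of knots $K_t$.}
Let $v$ have valence $2q$. In its equatorial disk, $G$ consists of $2q$ {\it rays}. Draw $40c(G)+12$ concentric circles, the {\it rings}. Cut off the rays inside the smallest ring, and join them in adjacent pairs by $q$ {\it caps}. Orient the rings alternately, so that the bigons bounded by the caps are coherently oriented. The coherently oriented faces of this grid are the black faces of a checkerboard coloring.

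Replace each double point $b$ of the grids by the positive 2-string braid with $2t+\epsilon_b$ crossings, where $\epsilon_b\in\{0,1\}$, following the orientations. If every $\epsilon_b$ is $0$, the components of the resulting link are the boundaries of the black faces, the outermost ones being joined up along $G$. Each braid involves two different components, at least one of which lies in a ball $B_v$. Regard the braids as the edges of a connected graph on the set of components, and put $\epsilon_b=1$ exactly on a spanning tree. This gives a knot $K_t$. Let $\nu_t$ be the total number of crossings in its braids.

Let $\Sigma_b$ be a small disk which cuts across the two strings of the braid $b$, and let $C_b=\partial\Sigma_b$. Collapsing these disks turns $K_t$ into a 4-valent spatial graph $G^+$, which is the planar grid in each $B_v$. The exterior $M$ of $K_t\cup\bigcup C_b$ does not depend on $t$, and the exteriors of the $K_t$ are fillings of $M$ along slopes tending to infinity.

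\step{2}{The manifold $M$ is irreducible, and each $C_b$ lies in a hyperbolic JSJ piece. Any system of disjoint disks $\Sigma_b'$ with $\partial\Sigma_b'=C_b$, each meeting $K_t$ twice, is isotopic to the system $\Sigma_b$.}
Let $M_v=M\cap B_v$, and let $S_v=M\cap\partial B_v$. The double of the grid in $B_v$ is a 4-valent plane graph $U$. Suppose that a partition of its vertices cuts at most four edges. Then at most two rings are cut. The uncut rings lie on one side, since there are at least six rays. If two rings were cut, no ray would be, which is impossible. So the other side lies in a single ring, and it is either one vertex or the two ends of a cap.

In particular $U$ has no cut with two edges. Also, two black faces share at most one vertex. So long braids at its vertices give a prime, twist-reduced diagram, and the double of $M_v$ along $S_v$ is hyperbolic. Thus $M_v$ is irreducible, $S_v$ is incompressible in it, and no incompressible annulus in it joins $S_v$ to a torus $\partial N(C_b)$. Any incompressible annulus in $M_v$ from $S_v$ to a meridian of $K_t$ is parallel into $\partial M$. So is any incompressible annulus in $M_v$ whose ends are meridians of $K_t$ or lie on the tori $\partial N(C_b)$.

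The rest of $M$ is the exterior of $G$. It is irreducible, and the $S_v$ are incompressible in it because $G$ has no cut vertex. An annulus in it from $S_v$ to a meridian gives a disk meeting $G$ once. By Definition~\ref{def:adm}(1) this disk cuts off a single arc of an edge, and by (2) the arc is unknotted. So the annulus is parallel into $\partial M$.

It follows that $M$ is irreducible. By cutting along the $S_v$, we see that $M$ contains no essential annulus with both ends on $\partial N(C_b)$. So the JSJ piece at $C_b$ is hyperbolic.

Each $\Sigma_b'$ gives an incompressible pair of pants in $M$, and every essential circle in a pair of pants is parallel to its boundary. The statements about annuli therefore let us isotope the $\Sigma_b'$ off the $S_v$, and then off the interiors of all the standard disks. Now $\Sigma_b\cup\Sigma_b'$ is a sphere in $B_v$, which meets $U$ in the vertex $b$ and two other points.

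Suppose that both of its sides contain other vertices. Assigning $b$ to either side cuts at most four edges. So one side contains a single vertex, joined to $b$ by a cap. The two edges joining it to $b$ leave $\Sigma_b$ on opposite sides, so three of its edges meet $\Sigma_b'$, which is impossible. Hence one side contains only two arcs from $\Sigma_b$ to $\Sigma_b'$. Split $b$ into two trivalent vertices, one on each side of $\Sigma_b$. Apply Lemma~\ref{lem:cone} to the boundaries of two adjacent faces at the vertex inside the sphere. It shows that the two arcs form a product, so $\Sigma_b'$ is parallel to $\Sigma_b$.

\vspace{6pt}
To prove Theorem~\ref{thm:knot}, suppose that for every $t$ a minimal diagram $D_t$ of $K_t$ has $c_t<\nu_t+c(G)$ crossings. In the remaining steps we derive a contradiction. Implied constants now do not depend on $t$.

\step{3}{The diagrams $D_t$ have a bounded number of twist regions.}
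We use the Kauffman bracket \cite{Ka}, normalized to give the Jones polynomial $V$ in the variable $z$. A positive full twist on two strings has eigenvalues $z$ and $z^3$, and the projection for $z^3$ is a nonzero multiple of the unoriented smoothing. If there are $\beta$ braids, then
\[V(K_t)=\sum_{j=0}^{\beta}z^{(\beta+2j)t}R_j(z),\]
where the $R_j$ are rational functions independent of $t$. Moreover $R_\beta\neq0$, since it is a nonzero multiple of the bracket of a link. So the highest degree of $V(K_t)$ is $3\nu_t/2+O(1)$.

Let $s_t$ be the number of circles in the all-$B$ state of $D_t$, where the $B$-smoothing of a positive crossing is the unoriented one. The state sum bounds the highest degree by $c_t+s_t/2$. Hence $s_t\geq c_t-O(1)$. Since $D_t$ is minimal, every state circle passes at least two crossings. The total number of passages is $2c_t$, so all but $O(1)$ of them belong to circles which pass exactly two. Such a circle bounds a bigon face, since otherwise its crossings are nugatory. So $D_t$ is made of $O(1)$ crossings and $O(1)$ chains of bigons, and all these chains are twisted in the same sense as our braids.

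After passing to a subsequence, the $D_t$ are obtained from one diagram by inserting full twists along disjoint crossing disks, with the number of twists on each disk tending to infinity. Let $C_1',\ldots,C_r'$ be the boundaries of these disks, and let $M'$ be the exterior of the augmented link. We choose the subsequence and the minimal diagrams so that $r$ is least.

\step{4}{For large $t$, all the disks $\Sigma_b$ are crossing disks of twist regions of $D_t$.}
No $C_j'$ bounds a disk in $M'$, since its twists could then be removed. As the $C_j'$ form an unlink, $M'$ is irreducible. The longitudes of two of them do not cobound an annulus in $M'$. Otherwise all the twists could be moved from one to the other, keeping the number of crossings and reducing $r$.

Let $Y$ be a Seifert fibered JSJ piece of $M'$. Since it lies in $S^3$ and $M'$ is not the exterior of a Hopf link, its base is a planar orbifold of negative Euler characteristic. We claim that for large $t$ the filled piece is Seifert fibered with incompressible boundary. If no $C_j'$ in $Y$ has its longitude as a fiber, then the orders of the new cone points tend to infinity, and the claim follows.

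Otherwise, any two regular fibers have linking number $0$. Then there are no exceptional fibers, and on any other $C_l'$ in $Y$ the fiber is a longitude or a meridian. The first case was excluded above. The second is impossible because $C_j'$ and $C_l'$ are unlinked. So only one of the at least three boundary tori of $Y$ is filled, along a slope meeting the fiber once, and the claim follows again.

Thus the hyperbolic JSJ pieces of the exterior of $K_t$ are the filled hyperbolic pieces of $M'$. By Step~2, they are also the filled hyperbolic pieces of $M$, and the $C_b$ are geodesics in them whose lengths tend to $0$. By rigidity and the Dehn filling theorem, for large $t$ the identification of the two descriptions of $K_t$ can be isotoped to send each $C_b$ to some $C_j'$. By Step~2, it can be made to send the disks $\Sigma_b$ to the corresponding crossing disks. We fix such a $t$ and write $D=D_t$ and $\nu=\nu_t$. The strings through $\Sigma_b$ are parallel, so the crossings of $D$ next to it are positive.

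\step{5}{We extract a diagram of $G$ from $D$.}
Collapsing the disks $\Sigma_b$ makes $D$ a diagram of $G^+$. Let $J_0$ and $J_1$ be the links obtained from $K_t$ by deleting one crossing from some of the braids, so that all their lengths become even, respectively odd. The components of $J_0$ were described in Step~1. Those of $J_1$ are the rings and some {\it circuits}, which consist of rays, caps and edges of $G$. Call a crossing of $D$ {\it $0$-regular} if its strands lie on two components of $J_0$ which share a braid. Call it {\it $1$-regular} if one strand lies on a ring and the other on a circuit.

Suppose that $h$ crossings are deleted to get $J_i$. We obtain a diagram of $J_i$ by deleting from $D$ one crossing next to each of the corresponding disks, and these $h$ crossings are $i$-regular. The linking numbers of the pairs of components in the definition add up to $(\nu-h)/2$, because one member of each pair lies in a ball $B_v$. So $D$ has at least $\nu$ crossings which are $i$-regular. For each $i$, fewer than $c(G)$ crossings fail to be $i$-regular.

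Each grid contains $4c(G)+1$ disjoint bands of ten consecutive rings, not including the first or last ring. So in one of these bands, every crossing on every edge is both $0$-regular and $1$-regular. Number its rings $0,\ldots,9$ outward. By $1$-regularity, the parts of the rays in this band cross no circuit, and its rings cross no ring. By $0$-regularity, ring $2$ crosses only edges between rings $0$ and $4$, and ring $7$ crosses only edges between rings $5$ and $9$.

In each grid keep only the rays outside ring $2$, and rings $2$ and $7$ with one edge removed from each. In the remaining diagram, the $2q$ edges between rings $4$ and $5$ have no crossings. Removing them leaves an inner part and an outer part whose projections are connected and disjoint. So a circle in $S_0$ separates these parts and meets each of the $2q$ edges once. The circles for different vertices can be chosen to bound disjoint disks containing the inner parts.

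Apply Lemma~\ref{lem:cone} to the vertical sphere over such a circle, and to the planar graph formed by the paths in rings $2$ and $7$ and the rays between them. Once the path in ring $2$ is contracted, the part inside the sphere is a cone. So we may redraw it as a vertex without crossings. Do this for every $v$, and delete the paths in the rings $7$. The result is a diagram of $G$. Each of its crossings is a crossing of $D$ with both strands on circuits, so it has fewer than $c(G)$ crossings. This contradiction proves Theorem~\ref{thm:knot}. \qed

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $G$, $G_*$ and $D_*$ from Theorem~\ref{thm:graph}, and apply Theorem~\ref{thm:knot} to $G$. We get a knot $K$ with $c(K)\geq\nu+c(G)$. Inserting the same tangles in $G_*$ gives the connected sum of $K$ with a trefoil. After taking mirror images if necessary, this trefoil is $T$. Inserting the diagrams of the tangles in $D_*$, we obtain
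\[c(K\#T)\leq\nu+c(G)-n\leq c(K)-n.\qedhere\]
\end{proof}

\end{document}
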